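\documentclass{amsart}

\usepackage{amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}
\newcommand{\cL}{\mathcal{L}}

\title[Critical Exponents of Convex Cocompact Subgroups]{Critical Exponents of Convex Cocompact Subgroups of Mapping Class Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We show that a convex cocompact, or just purely pseudo-Anosov, subgroup of the genus $g$ mapping class group has critical exponent at most $(3+o(1))g$ in the Teichm\"uller metric. This is half the exponent of the whole group, and it is asymptotically sharp. The proof rests on an inequality for pairs of multicurves whose constants do not depend on the genus.
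\end{abstract}

\maketitle

\tableofcontents

\section{Statement of Results}

How fast a convex cocompact subgroup of a lattice can grow depends on the ambient geometry. The fundamental group of a closed hyperbolic $3$-manifold has free convex cocompact subgroups with critical exponent arbitrarily close to its own \cite{Bow}. In quaternionic hyperbolic space, Corlette \cite{Cor} found a definite gap between lattices and all other discrete groups. We address this question for mapping class groups.

Let $S$ be a closed oriented surface of genus $g\geq2$, with mapping class group $\Mod(S)$, Teichm\"uller space $\Teich(S)$ and Teichm\"uller metric $d_T$. The critical exponent $\delta(G)$ of $G<\Mod(S)$ is the abscissa of convergence of $\sum_{\gamma\in G}e^{-sd_T(x,\gamma x)}$. By \cite{ABEM}, the exponent of $\Mod(S)$ is
$$h=6g-6.$$
Following Farb and Mosher \cite{FM}, a finitely generated $G$ is convex cocompact if it has a quasiconvex orbit. Such a group is purely pseudo-Anosov, by which we mean that all its elements of infinite order are pseudo-Anosov. For nonelementary convex cocompact $G$, Gekhtman \cite{Gek} and Gekhtman--Ma \cite{GeMa} showed that the number of orbit points in a ball of radius $R$ is asymptotic to a multiple of $e^{\delta(G)R}$. Their results leave open how large $\delta(G)$ can be. We prove:

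\begin{thm}\label{main}
There is an absolute constant $C$ such that for every $g\geq3$ and every purely pseudo-Anosov subgroup $G<\Mod(S)$,
$$\delta(G)\leq 3g-3+C\,\frac{g\log\log g}{\log g}.$$
\end{thm}

\begin{thm}\label{lower}
For every $g\geq2$ and $\epsilon>0$ there is a free convex cocompact subgroup $G<\Mod(S)$ with $\delta(G)\geq 3g-3-\epsilon$.
\end{thm}

Thus
$$\lim_{g\to\infty}\ \sup_{G\text{ convex cocompact}}\ \frac{\delta(G)}{\delta(\Mod(S))}=\frac12 .$$
Theorem \ref{main} does not assume that $G$ is finitely generated. It says that in large genus, any subgroup whose exponent is noticeably more than $h/2$ contains a reducible element of infinite order. It also bounds the size of limit sets in the $(6g-7)$-dimensional sphere $PMF$.

\begin{thm}\label{dim}
The limit set of a convex cocompact subgroup $G<\Mod(S)$ has Hausdorff dimension at most $(h+\delta(G))/2-1$, and hence at most $(9/2+o(1))g$, uniformly in $G$.
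\end{thm}

The factor $1/2$ has the same origin as in Kesten's theorem for free groups \cite{Kes}. Fix an end of a regular tree. A step towards that end is predictable, and every step is towards it in one of the two directions of time. In our setting a measured foliation plays the part of the end. No foliation is invariant under a nonelementary $G$. But a torsion-free purely pseudo-Anosov group acts freely on simple closed curves, so a foliation can be attached equivariantly to each curve. In large genus a shortest curve remains cheap to name for a time comparable to $\log g$. Along a geodesic segment of that length it supplies a foliation which can be recognized from both endpoints. The next theorem, our main technical result, expresses what one gains from such a foliation.

\begin{thm}\label{weights}
There are absolute constants $C,t_*$ with the following property. Let $t\geq t_*$ be an integer with $g\leq e^{25t}$, and let $N$ be a power of $2$, large in terms of $t$. Then there is a function $w(\eta\,|\,\zeta,X)\geq0$ of two multicurves and a point of $\Teich(S)$ such that $\sum_\eta w(\eta\,|\,\zeta,X)\leq1$ for all $\zeta$ and $X$, and
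$$w(\eta\,|\,\zeta,X)\;w(\zeta\,|\,\eta,X')\geq t^{-Ch}\,(N^2e^{s})^{-h}$$
whenever $s\geq0$, $i(\eta,\zeta)\leq gN^2e^s$, the systoles of $X$ and $X'$ are at least $e^{-25t}$, and $\Ext_X(\eta),\Ext_{X'}(\zeta)\leq N^2e^{25t}$.
\end{thm}

The main difficulty is uniformity in the genus. A segment of length comparable to $\log g$ gains only a factor $g^{cg}$, so we cannot use thin triangles, compactness, or any other tool whose constants depend on $S$. Moreover, on this time scale the surface behaves like a product of many pieces, some moving towards the chosen foliation and some away from it. We deal with this by linear algebra. The foliation gives linear coordinates on multicurves, and each multicurve determines a short list of linear functionals. We show that the functionals on the list of $\zeta$ which are small on $\eta$, and those on the list of $\eta$ which are small on $\zeta$, have ranks adding up to nearly $h$. The coordinates are a form of Thurston's shear coordinates \cite{Th}. The proof uses the Haken sum of $\eta$ and $\zeta$, and a random decomposition in the spirit of Clarkson and Shor \cite{CS}.

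The closest earlier result is due to Yang \cite{Ya}, who proved that $\delta(G)<h$ for each convex cocompact $G$, with a gap depending on $G$. He also showed that quasiconvex free \emph{semigroups} have exponents arbitrarily close to $h$. See \cite{CRSZ,Rag} for related strict inequalities. The amenability criteria of \cite{CDS,Cou} relate growth gaps to nonamenability, but give no control of their size as the genus grows. The lower bound $h/2$ is familiar for normal subgroups \cite{AC}, and the proof of Theorem \ref{lower} adapts the usual conjugation argument. By \cite{AC} and Theorem \ref{main}, the purely pseudo-Anosov normal subgroups of \cite{DGO} have exponent $(1/2+o(1))h$. Theorem \ref{main} has no content in small genus, and we do not know the true size of its error term.

\section{Background on Teichm\"uller Theory}\label{background}

The letters $C$ and $c$ denote positive absolute constants, which may change from line to line. Constants $C_0$ may depend on $S$ and on other fixed data. A multicurve is a nonempty union of disjoint essential simple closed curves, up to isotopy. Parallel components are allowed, and $u\eta$ consists of $u$ parallel copies of $\eta$. We regard multicurves as points of the space $MF$ of measured foliations.

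We write $\Ext_X$ for extremal length, $\ell_X$ for hyperbolic length, and $\sys(X)$ for the hyperbolic systole. We use the following standard facts.
\begin{itemize}
\item Moving a distance $d$ in $\Teich(S)$ changes extremal and hyperbolic lengths by a factor of at most $e^{2d}$ \cite{Ker,Wol}.
\item We have $i(\eta,\zeta)^2\leq\Ext_X(\eta)\Ext_X(\zeta)$ \cite{Min93}. Taking the hyperbolic metric in the definition of extremal length gives $\ell_X(\eta)^2\leq4\pi g\Ext_X(\eta)$.
\item Two foliations which jointly fill $S$ are the vertical and horizontal foliations of a unique quadratic differential \cite{GM}. We call its underlying point of $\Teich(S)$ the \emph{base point} of the pair. At the base point, both extremal lengths and the intersection number are equal to the area.
\item We have $\sys(X)\leq2\log(4g)$. The number of simple closed geodesics of length at most $L$ is at most $(g-1)e^{L+6}+3g-3$ \cite[Lemmas 5.2.1 and 6.6.4]{Bus}.
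\end{itemize}

\section{Square-Tiled Surfaces Near a Point}

\begin{prop}\label{squares}
There is an absolute $c>0$ such that for every $y\in\Teich(S)$ and all sufficiently large $N$, there are at least $c^gN^{2h}$ filling pairs of multicurves $(\eta,\eta')$ with $i(\eta,\eta')\leq gN^2$ and base point within distance $1$ of $y$.
\end{prop}

\begin{proof}
The Bers embedding identifies $\Teich(S)$ with a domain in a complex normed space of real dimension $h$, with $y$ at the origin. If $B$ is the open unit ball, this domain contains $2B$ and lies in $6B$. By Royden's theorem $d_T$ is the Kobayashi metric; see \cite{Hub} for these facts. So $B$ lies within distance $1$ of $y$, and at points of $B$ the Teichm\"uller norm is at least $1/7$ of the given norm. Let $B^\circ$ be the open dual ball. Then the open subset $\Omega=B\times(g/7)B^\circ$ of the cotangent bundle consists of quadratic differentials of area less than $g$. By the Bourgain--Milman inequality \cite{BM}, its Liouville volume is
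$$(g/7)^h\vol(B)\vol(B^\circ)\geq(g/7)^h(c/h)^h\geq c^g .$$

The principal stratum has full measure. On it, the class of $\omega=\sqrt q$ in the anti-invariant cohomology of the orientation double cover is a local coordinate. For a tangent vector with Beltrami differential $\beta$, the $(0,1)$-part of $\dot\omega$ is $\omega\beta$. So $\int\omega\wedge\dot\omega$ is an absolute nonzero multiple of the tautological $1$-form $\int q\beta$. Thus the canonical symplectic form is an absolute multiple of the cup product; compare \cite{Mas,BKN}.

Consider the lattice of classes whose periods on integral anti-invariant cycles lie in $2\mathbb Z[i]$. The intersection form on these cycles is integral and nondegenerate, so this lattice has Liouville covolume at most $C^h$. At a lattice point every saddle connection has holonomy in $\mathbb Z[i]$. The surface is then tiled by unit squares, and its two foliations are multicurves. For large $N$, at least $c^gN^{2h}$ lattice points $q$ have $q/N^2\in\Omega$. They give distinct pairs with the required properties.
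\end{proof}

\section{Multicurves Transverse to a Foliation}\label{transverse}

Until the end of Section \ref{weightsec}, fix a measured foliation $\xi$ with only three-pronged singularities, no closed leaves and no saddle connections. It is minimal. Its singular set $\Sigma$ has $4g-4$ points, so it has fewer than $12g$ separatrices. We call its leaves vertical.

Let $\widehat S\to S$ be the orientation double cover of $\xi$, branched over $\Sigma$, with involution $\iota$. Let $V$ be the $(-1)$-eigenspace of $\iota$ in $H_1(\widehat S;\mathbb R)$. It has dimension $h$, and the intersection form is nondegenerate on it. A path in $S$ which meets $\Sigma$ exactly in its endpoints has two lifts. Their difference is an integral element of $V$, defined up to sign, which we call the \emph{class} of the path. The classes of the edges of any cell decomposition of $S$ with vertex set $\Sigma$ span $V$, as one sees by lifting the decomposition.

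Every multicurve $\eta$ fills $S$ together with $\xi$, so it has a representative transverse to $\xi$ and disjoint from $\Sigma$. We always use such representatives. Orient the preimage of $\eta$ so that the oriented leaves in $\widehat S$ cross it positively. This gives an integral class $\widehat\eta\in V$. For $P\in V$ write $\langle P,\eta\rangle$ for the intersection number of $P$ with $\widehat\eta$. If $P$ is the class of a path which meets $\eta$ in $n$ points, then
\begin{equation}\label{value}
|\langle P,\eta\rangle|\leq2n .
\end{equation}

\begin{lem}\label{inj}
Two transverse multicurves can be put in minimal position by sliding them along the leaves. The class $\widehat\eta$ depends only on the isotopy class of $\eta$, and determines it.
\end{lem}

\begin{proof}
By the Poincar\'e--Hopf formula, a bigon or annulus with transverse sides contains no singularity. As there are no closed leaves, it is foliated by segments from one side to the other. So bigons can be removed by sliding, and isotopic multicurves have the same class.

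Suppose $\widehat\eta=\widehat\zeta$. Cancel common components and put what remains in minimal position. Suppose something remains. On the complement of the preimages there is a locally constant function $f$ which, along oriented leaves, rises by $1$ at $\eta$ and drops by $1$ at $\zeta$. The function $f+f\circ\iota$ is constant, and we normalize it to be $0$. Then $f$ vanishes at the branch points and has a positive maximum. A complementary region where $f$ is maximal contains no branch point and is disjoint from its image under $\iota$. Every leaf crosses it from $\eta$ to $\zeta$. It therefore projects to a bigon or annulus between $\eta$ and $\zeta$, a contradiction.
\end{proof}

\begin{lem}\label{apriori}
For each $X\in\Teich(S)$ there is a basis $\mathcal B_X$ of $V$, consisting of integral classes, such that for all $P\in\mathcal B_X$ and all multicurves $\eta$,
$$|\langle P,\eta\rangle|\leq Cg^{3/2}\min\{1,\sys(X)\}^{-3}\Ext_X(\eta)^{1/2}.$$
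\end{lem}

\begin{proof}
Put $r=\min\{1,\sys(X)\}/10$. Discs of radius $2r$ embed in $X$. Hence $\diam X\leq Cg/r$, and a geodesic segment of length $r$ crosses the geodesic $\eta$ at most $\ell_X(\eta)/r$ times.

Straighten $\xi$ to a geodesic lamination, so that the singularities correspond to its complementary ideal triangles. The Delaunay decomposition of $X$ with vertices at the incenters of these triangles has edges of length at most $2\diam X$. Choose $\mathcal B_X$ among their classes.

The geodesic $\eta$ gives a transverse representative once each singularity is placed in the component of its triangle minus $\eta$ which touches all three sides. That component meets the inscribed disc, since two connected sets touching all three sides of a triangle must meet. Moving singularities inside their triangles does not change classes. So each $P\in\mathcal B_X$ is represented by a path made of three geodesic segments, of total length at most $2\diam X+2$. This path meets $\eta$ at most $Cgr^{-3}\ell_X(\eta)$ times. Now use \eqref{value}.
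\end{proof}

A transverse multicurve $\zeta$ defines a half-translation structure on $S$ with vertical foliation $\xi$. Give length $1$ to each leaf segment between consecutive points of $\zeta$, and length $1/2$ to the initial segment of each separatrix. Then $\zeta$ is horizontal, and all nonsingular horizontal leaves are closed.

The first $L$ points of $\zeta$ on each separatrix will be called the \emph{$L$-marks} of $\zeta$. There are at most $12gL$ of them. An arc of $\zeta$ between two $L$-marks has a class, namely that of the path which goes out along one separatrix, follows the arc, and returns along the other separatrix. Let $\cL(\zeta;L,k)$ be the set of classes, up to sign, of such arcs with at most $k$ of the $L$-marks in their interior. Sliding $\zeta$ does not change this set, and
\begin{equation}\label{scaling}
\cL(u\zeta;uL,k)=\cL(\zeta;L,k).
\end{equation}

\begin{lem}\label{size}
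For $k\geq1$ we have $|\cL(\zeta;L,k)|\leq Cgk^2$.
\end{lem}

\begin{proof}
In the flat structure of $\zeta$, take the initial segments of length $L$ of the separatrices. The horizontal first return map to the two sides of these segments is a piecewise isometry with at most $Cg$ pieces. So the $j$-th return has at most $Cgj$ pieces, and the class of the returning arc is constant on each. Sum over $j\leq k+1$.
\end{proof}

\section{Cutting the Sum of Two Multicurves}\label{cutting}

In this section and the next, fix $K\geq100$, a power of two $R\geq1000$, and transverse multicurves $\eta,\zeta$ in minimal position. Smooth each crossing of $\eta\cup\zeta$ in the way which keeps it transverse to $\xi$. The result is the Haken sum $\theta$. Give $S$ the flat structure of $\theta$.

We recover $\eta\cup\zeta$ from $\theta$ by inserting, for each crossing, a thin letter X between two adjacent strands. Consequently:
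\begin{itemize}
\item a vertical segment of length $L$ meets $\eta\cup\zeta$ in between $L-2$ and $L+2$ points, counted with multiplicity;
\item the measure $\mu$ given by vertical length along $\eta\cup\zeta$ has total mass $2i(\eta,\zeta)$.
\end{itemize}
The \emph{width} of a horizontal arc is the number of times it meets $\eta\cup\zeta$. Integrating the width over the horizontal arcs of a rectangle gives its $\mu$-mass.

\subsection*{Long cylinders}
The \emph{drop} of a maximal flat cylinder is the vertical length of its closed geodesics. Its \emph{height} is the length of a vertical segment crossing it. The \emph{depth} of one of its points is the vertical distance to the nearer boundary component. Call the cylinder \emph{long} if its drop is at most $R$ and its height is at least $100R$.

\begin{lem}\label{disjoint}
Distinct long cylinders have disjoint interiors. In particular there are at most $3g-3$ of them.
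\end{lem}

\begin{proof}
Suppose two of them overlap. They are not parallel; let their slopes be $m,m'$ with $|m|\geq|m'|$. A closed geodesic of the first, of horizontal length $a$, crosses the second completely. Hence $100R\leq|m-m'|a\leq2|m|a\leq2R$, which is absurd.
\end{proof}

In each long cylinder $Z$ choose singularities $A,A'$, one on each boundary component. Let $e,e'$ be the vertical segments crossing $Z$ from $A,A'$. If $H$ is the height and $R\leq z\leq H-R$, let $I_z$ be the horizontal arc which leaves $e$ at distance $z$ from $A$, in a fixed direction, and goes once around $Z$. The \emph{core class} $Q_Z$ is the class of the path from $A$ along $e$, around $I_z$, and back along $e$. The \emph{crossing class} $P_Z$ is the class of the path from $A$ along $e$, along $I_z$ as far as $e'$, and along $e'$ to $A'$. The intersection number of $Q_Z$ and $P_{Z'}$ is $\pm2$ if $Z=Z'$, and $0$ otherwise. So the core classes are linearly independent.

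Let $S_0$ be obtained from $S$ by deleting the points of depth more than $5R$ in long cylinders. Each long cylinder meets $S_0$ in two \emph{collars}.

\subsection*{Random cuts}
Let $b_j\in(0,\infty]$ be the distance at which the $j$-th separatrix first reaches $\partial S_0$. Let $E_j$ be independent exponential random variables with mean $KR$. The $j$-th \emph{cut} is the initial segment of the separatrix of length
$$r_j=\min\{60R+E_j,\ b_j,\ K^2R\}.$$
Its far endpoint is its \emph{tip}. Call the cut \emph{stopped} if $r_j=b_j$, \emph{free} if $r_j<\min\{b_j-5R,K^2R\}$, and \emph{bad} otherwise. A cut is bad with probability at most $6/K$. The tip of a free cut lies outside the long cylinders. The cuts along $e$ and $e'$ are stopped, so every collar is crossed by a cut.

\begin{lem}\label{sweep}
Let $I\subset S_0$ be a horizontal arc whose interior misses the cuts.
\begin{enumerate}
\item We can slide $I$ vertically by any distance less than $60R$, in either direction, without its interior meeting $\Sigma$.
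\item If both endpoints of $I$ lie on one separatrix, at distances $v,v'\geq60R$ from its singularity, then $|v-v'|>R$.
\end{enumerate}
Also, every closed horizontal leaf in $S_0$ meets a cut.
\end{lem}

\begin{proof}
A cut shorter than $60R$ is stopped, and its separatrix then stays outside $S_0$ for a length of at least $90R$. So any point of $S_0$ on a separatrix, within $60R$ of its singularity, lies on a cut. This proves (1).

Suppose $|v-v'|\leq R$ in (2). If $I$ leaves and returns on the same side of the separatrix, sliding it by $|v-v'|/2$ makes its endpoints coincide. We get a horizontal arc equal to its own reverse, which is impossible. Otherwise the rectangle swept out by $I$ closes up to an immersed cylinder of drop at most $R$ and height at least $119R$, in which the endpoints of $I$ have depth at least $59R$. This contradicts $I\subset S_0$. The last assertion follows in the same way.
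\end{proof}

\subsection*{Bands}
A \emph{band} is an immersed rectangle with no singularity in its interior, whose vertical sides lie on separatrices. Its class is that of the path which goes out along one separatrix, across the rectangle, and back along the other. We select bands of two kinds, which we call \emph{basic}.

First, from the tip of each free cut draw horizontal arcs to the left and right, until they meet a cut. Such an arc does not reach $\partial S_0$: if it enters a long cylinder, it meets $e$ or $e'$ within one turn, at depth at most $R$. Almost surely it does not end in $\Sigma$. Slide it a distance $R$, away from the singularity of the cut on which it ends. By Lemma \ref{sweep} this sweeps out a band.

Second, for each two consecutive stopped cuts in a collar, take the band of horizontal arcs which leave the first at depth between $2R$ and $3R$ and end on the second.

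Every basic band has height $R$, and its vertical sides lie within $K^2R+R$ of the singularities of their separatrices.

\begin{lem}\label{span}
The classes of the basic bands, the crossing classes, and two further classes for each bad cut together span $V$.
\end{lem}

\begin{proof}
Form the graph consisting of the cuts, the circles of $\partial S_0$, and the two horizontal arcs from each free or bad tip to the first cut or circle. Its complementary regions in $S_0$ are flat, with geodesic sides and angles at most $\pi$. By Gauss--Bonnet each is a disc or an annulus without corners. Such an annulus cannot be bounded by a circle of $\partial S_0$, since a cut ends on each circle. It cannot be vertical, and by Lemma \ref{sweep} it cannot be horizontal. So all the regions are discs.

For each long cylinder $Z$, add an arc across $Z\setminus S_0$ joining the tips on $e$ and $e'$, chosen to represent $P_Z$. If an arc from a bad tip ends on a circle, slide its endpoint along the circle to the nearest cut. Now collapse each cut to its singularity. We obtain a cell decomposition with vertex set $\Sigma$, whose edges have the listed classes.
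\end{proof}

\begin{lem}\label{overlap}
For every point of $S$, the expected number of times it is covered by the interiors of basic bands is at most $9$.
\end{lem}

\begin{proof}
The bands of the second kind have disjoint interiors. For the first kind, fix a vertical segment $\sigma$ and a horizontal direction. Count the points $z\in\sigma$ from which the leaf in this direction stays in $S_0$ and reaches a free tip before any other point of a cut. We claim that the expected count is at most $2|\sigma|/R$. Applying this in both directions, to the segment reaching a distance $R$ above and below the given point, gives the bound $8$ that we need.

Follow the leaf from $z$ for one period, or until it leaves $S_0$. List its passages through the segments of length $\min\{b_j,K^2R\}$ which can be covered by cuts. Say that the $n$-th passage is on the separatrix $j$, at distance $v$ from the singularity. Locally $v$ is a function of $z$ with slope $\pm1$. Let $f_n(z)$ be the density at $v$ of $r_j$, restricted to the event that this cut is free and no earlier passage lies on a cut. The expected count is $\int_\sigma\sum_nf_n(z)\,dz$.

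Suppose $f_n(z)>0$. By Lemma \ref{sweep}(2), all earlier passages through the separatrix $j$ are at distance more than $v+R$ from its singularity. So if $60R+E_j\in[v,v+R]$, and the other cuts miss the earlier passages, then the $n$-th passage is the first to lie on a cut. The density of $E_j$ changes by a factor less than $2$ over a length $R$, so this event has probability at least $Rf_n(z)/2$. These events are disjoint for distinct $n$. Hence $\sum_nf_n(z)\leq2/R$.
\end{proof}

\section{The Rank Inequality}

Let $M\geq K^2$ be a power of $2$, and let $k\geq K^3\log_2M$. For $u>0$, let $d(u)$ be the dimension of the span of all classes
$$P\in\cL(\zeta;L,k)\quad\text{with}\quad|\langle P,\eta\rangle|\leq u,$$
where $L$ ranges over the powers of $2$ in $[R,4MR]$. Define $d'(u)$ in the same way, with $\eta$ and $\zeta$ exchanged.

\begin{prop}\label{rank}
If $i(\eta,\zeta)\leq gR^2/K$, then at least one of the following holds:
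\begin{enumerate}
\item $d(6K^2R)+d'(6K^2R)\geq h-Cg/K$;
\item $d(21R/M)+d'(21R/M)\geq g/K$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $W$ and $W'$ be the spans which define $d(6K^2R)$ and $d'(6K^2R)$. We will use the following observation repeatedly. Suppose that the part of a band between two horizontal arcs has $n$ points of $\zeta$ on its left side. As $\zeta$ is transverse to the vertical direction, each of these strands either reaches the right side or crosses one of the two arcs. So the number of arcs of $\zeta$ which cross the band is at least $n$ minus the sum of the two widths. Each of these arcs has the class of the band. The same holds for $\eta$.

\smallskip
\emph{Basic bands.} Let $L$ be the power of $2$ in $[2K^2R,4K^2R)$. Call a basic band exceptional if its $\mu$-mass exceeds $R^2/100$, or if its interior contains more than $kR/10$ of the $L$-marks of $\eta$ and $\zeta$. We count both with multiplicity. By Lemma \ref{overlap}, the expected number of exceptional bands is at most
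$$C\frac{i(\eta,\zeta)}{R^2}+C\frac{gL}{kR}\leq\frac{Cg}{K}.$$
Fix a choice of cuts for which the number of exceptional bands and bad cuts is at most $Cg/K$.

A band which is not exceptional has horizontal arcs of width at most $R/25$ in its top quarter and in its bottom quarter. Between them its left side has at least $R/4-1$ points of one of the two multicurves, say $\zeta$. So at least $R/10$ arcs of $\zeta$ cross the band. Their endpoints are $L$-marks, and one of them has at most $k$ of the $L$-marks in its interior. So the class $P$ of the band is in $\cL(\zeta;L,k)$. Represent $P$ using one of the two arcs of small width. The resulting path meets $\eta$ at most $3K^2R$ times, so $P\in W$ by \eqref{value}. In the other case $P\in W'$.

\smallskip
\emph{Long cylinders.} Discard the long cylinders of $\mu$-mass more than $R^2/100$. There are at most $200g/K$ of them. Let $Z$ be one of the others, of height $H$. Every subinterval of $[R,H-R]$ of length $R$ contains a $z$ for which $I_z$ has width at most $R/100$. Call such $z$ \emph{good}. Using a good $z$ and closing $I_z$ up along $e$, we see that
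\begin{equation}\label{corevalue}
|\langle Q_Z,\eta\rangle|,\ |\langle Q_Z,\zeta\rangle|\leq6R .
\end{equation}

Suppose that $e$ contains at least $10R$ points of $\zeta$, and let $z_1$ be the position of the $5R$-th one. Apply the observation between good values in $[R,2R]$ and $[z_1,z_1+R]$. It gives at least $R$ arcs of $\zeta$ which go once around $Z$ and join $8R$-marks on $e$. Thus
\begin{equation}\label{corelist}
Q_Z\in\cL(\zeta;8R,k),
\end{equation}
unless the interior of $Z$ contains more than $kR$ of these marks. The cylinders are disjoint, so the latter happens for at most $96g/k$ of them. Discard these, and do the same with $\eta$ in place of $\zeta$. The remaining cylinders are of three types.

(a) \emph{The segment $e$ contains at least $10R$ points of each multicurve.} Then $Q_Z\in W\cap W'$, by \eqref{corevalue} and \eqref{corelist}.

(b) \emph{It contains fewer than $10R$ points of one of them, say $\zeta$, and $H\leq MR$.} Apply the observation to the band from $e$ to $e'$, between good values in $[R,2R]$ and $[H-2R,H-R]$. At least $H/2$ arcs of $\eta$ cross this band. Their endpoints are $L$-marks of $\eta$, where now $L$ is the power of $2$ in $[2H,4H)$. So $P_Z\in\cL(\eta;L,k)$, unless the interior of $Z$ contains more than $kH/2$ of these marks. For each $L$ this happens for at most $96g/k$ cylinders. There are at most $2\log_2M$ values of $L$, so we may discard these cylinders too. Represent $P_Z$ using the good value in $[H-2R,H-R]$. This path meets $\zeta$ at most $14R$ times. Hence $P_Z\in W'$.

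(c) \emph{It contains fewer than $10R$ points of one of them, say $\zeta$, and $H>MR$.} Then it contains at least $10R$ points of $\eta$, so $Q_Z\in\cL(\eta;8R,k)$. For almost every $z\in[R,H-R]$, the number $\frac12|\langle Q_Z,\zeta\rangle|$ is at most the width of $I_z$ plus the number of points of $\zeta$ on $e$ between the ends of $I_z$. The integral of this bound over $z$ is at most $R^2/100+10R^2$. Therefore
$$|\langle Q_Z,\zeta\rangle|\leq 21R^2/H\leq21R/M .$$

\smallskip
\emph{Conclusion.} The core classes are independent. So if there are at least $g/K$ cylinders of type (c), then (2) holds. Otherwise discard them as well. In all we have discarded at most $Cg/K$ cylinders. Let $a$ be the number of cylinders of type (a). Lemma \ref{span} gives $\dim(W+W')\geq h-a-Cg/K$, while $\dim(W\cap W')\geq a$. Adding these inequalities gives (1).
\end{proof}

\section{Forward and Backward Weights}\label{weightsec}

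\begin{proof}[Proof of Theorem \ref{weights}]
Put
$$K=t,\qquad J=130t,\qquad M=2^{3000t^2},\qquad k=t^6,$$
and let $N\geq1000M$. We take $t_*$ large enough for all the estimates below. Let $\cL(\zeta,X)$ be the union of $\mathcal B_X$ and of the sets $\cL(\zeta;L,k)$, where $L$ ranges over the powers of $2$ in $[N/M,NM^2]$. By Lemma \ref{size} it has at most $Cgt^{14}$ elements.

For $1\leq i\leq h$, let $\lambda_i$ be the least $u\geq N/M$ such that the classes $P\in\cL(\zeta,X)$ with $|\langle P,\eta\rangle|\leq u$ span a space of dimension at least $i$. Define
$$w(\eta\,|\,\zeta,X)=\frac{t^{-17h}}{\lambda_1\cdots\lambda_h}\quad\text{if }\lambda_h\leq Ne^J,$$
and $w(\eta\,|\,\zeta,X)=0$ otherwise.

We first bound the sum over $\eta$. To each $\eta$ of positive weight associate a basis $P_1,\dots,P_h$ in $\cL(\zeta,X)$ with $|\langle P_i,\eta\rangle|\leq\lambda_i$, and the powers of two $u_i\in[\lambda_i,2\lambda_i)$. The unordered set of pairs $(P_i,u_i)$ has at most
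$$\binom{|\cL(\zeta,X)|}{h}(Ct^2)^h\leq(Ct^{16})^h$$
possible values. By Lemma \ref{inj}, $\eta$ is determined by the integers $\langle P_i,\eta\rangle$. So each value comes from at most $\prod3u_i$ multicurves, each of weight at most $t^{-17h}\prod(2/u_i)$. The total weight is therefore at most $(Ct^{16})^ht^{-17h}\leq1$.

Now let $\eta,\zeta,X,X'$ be as in the statement, and let $\lambda'_i$ be the numbers which define $w(\zeta\,|\,\eta,X')$. By Lemma \ref{apriori}, $\lambda_h,\lambda_h'\leq Ne^J$. It remains to show that
\begin{equation}\label{product}
\prod_{i=1}^h\lambda_i\lambda_i'\leq t^{Ch}(N^2e^s)^h .
\end{equation}

Let $U$ be the power of $2$ in $[KN^2e^s,2KN^2e^s)$. Call a pair $(u,v)$ of powers of $2$ in $[Ne^{-J},Ne^J]$ admissible if $uv=U$. For such a pair, Proposition \ref{rank} applies to $v\eta$ and $u\zeta$ with $R=U$, since
$$i(v\eta,u\zeta)=U\,i(\eta,\zeta)\leq gU^2/K .$$
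By \eqref{scaling}, the classes it involves belong to $\cL(\zeta,X)$ and $\cL(\eta,X')$. Its threshold $6K^2R$ becomes $6K^2u$ for $\eta$ and $6K^2v$ for $\zeta$, and similarly for the threshold $21R/M$.

Suppose that alternative (2) holds for some admissible pair. Then at least $g/K$ of the numbers $\lambda_i,\lambda_i'$ are at most $21Ne^J/M$. The left side of \eqref{product} is then at most $(Ne^J)^{2h}(21/M)^{g/K}$. By the choice of $M$, this is at most $N^{2h}$.

Otherwise alternative (1) holds for every admissible pair. Let $D=\min\{h,\lfloor Cg/K\rfloor\}$, with the constant of that alternative, and put $\kappa=6K^2$. We claim that
$$\lambda_i\lambda'_j\leq2\kappa^2U\qquad\text{when }i+j=h-D+1 .$$
If not, let $u$ be the largest power of $2$ with $\kappa u<\lambda_i$, and let $v=U/u$. Then $\kappa v\leq2\kappa^2U/\lambda_i<\lambda_j'$. So $u,v<Ne^J$, and since $uv\geq N^2$ the pair is admissible. The two dimensions in alternative (1) are at most $i-1$ and $j-1$. Their sum is less than $h-D$, a contradiction.

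The claim accounts for $h-D$ pairs of factors in \eqref{product}. Bounding the other factors by $Ne^J$, we get
$$\prod_{i=1}^h\lambda_i\lambda_i'\leq(2\kappa^2U)^{h-D}(Ne^J)^{2D}\leq(CK^5N^2e^s)^he^{2JD}.$$
Since $JD\leq Cg$, this proves \eqref{product}.
\end{proof}

\section{The Upper Bound for Orbit Growth}

\begin{proof}[Proof of Theorem \ref{main}]
Since $\delta(G)\leq h$, we may assume that $g$ is larger than any given absolute constant. Passing to a subgroup of finite index does not change $\delta(G)$, so we may assume that $G$ is torsion-free. Then $G$ acts freely on isotopy classes of essential simple closed curves.

Fix $x\in\Teich(S)$ and a finite subset $\mathcal F\subset G$. We will bound a weighted sum over $\mathcal F$ independently of $\mathcal F$. Let $N$ be a power of $2$, large in terms of $\mathcal F$. Let $w_t$ be the function of Theorem \ref{weights}, and put $w_t=0$ when that theorem does not apply to $t$ and $N$.

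Choose one curve in each $G$-orbit. For a curve $\alpha$, let $\gamma_\alpha\in G$ be the unique element which takes the chosen curve in its orbit to $\alpha$, and set
$$w_{\alpha,t}(\eta\,|\,\zeta,X)=w_t(\gamma_\alpha^{-1}\eta\,|\,\gamma_\alpha^{-1}\zeta,\gamma_\alpha^{-1}X).$$
This is unchanged when an element of $G$ is applied to $\alpha,\eta,\zeta,X$ simultaneously, and it still satisfies both conclusions of Theorem \ref{weights}. This is the only use of the hypothesis on $G$.

\smallskip
\emph{Chains and their weights.} A \emph{chain} is a sequence of multicurves $\eta_0,\dots,\eta_{2n+1}$ in which each pair $(\eta_{2j},\eta_{2j+1})$ fills, together with a label $(\alpha,t)$ on each step from $\eta_i$ to $\eta_{i+1}$. Here $\alpha$ is a curve and $t$ is a positive integer. Let $X_j$ be the base point of $(\eta_{2j},\eta_{2j+1})$, and put $X_{-1}=x$. The \emph{location} $X$ of the step from $\eta_i$ to $\eta_{i+1}$ is $X_{j-1}$ if $i=2j$, and $X_j$ if $i=2j+1$. It depends only on $\eta_0,\dots,\eta_i$. Give this step the weight
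$$\frac{e^{-2g}}{4t^2}\;w_{\alpha,t}(\eta_{i+1}\,|\,\eta_i,X)\quad\text{if }\ell_X(\alpha)\leq g,$$
and weight $0$ otherwise. The weight $F$ of a chain is the product of the weights of its steps.

At most $e^{2g}$ curves satisfy $\ell_X(\alpha)\leq g$, by Section \ref{background}. So the total weight of all possible next steps is at most $1/2$. Hence the chains with a given $\eta_0$ have total weight at most $1$. In particular,
\begin{equation}\label{kraft}
\text{the chains with }\Ext_x(\eta_0)\leq C_0N^2\text{ have total weight at most }C_0N^h,
\end{equation}
since the number of multicurves of extremal length at most $C_0N^2$ is $O(N^h)$.

\smallskip
\emph{The chains of a group element.} For $y\in\Teich(S)$ put
$$t(y)=\Big\lceil\tfrac1{20}\log\max\{g,1/\sys(y)\}\Big\rceil .$$
Then $|t(y)-t(y')|\leq d_T(y,y')/10+1$. Given $\gamma\in\mathcal F$, define points $y_0=x,y_1,\dots,y_n$ in order along $[x,\gamma x]$ by $d_T(y_j,y_{j+1})=t_j$, where $t_j=t(y_j)$. Stop at the first $n$ for which $d_T(y_n,\gamma x)\leq t_n$. Then
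$$\sum_{j<n}t_j\leq d_T(x,\gamma x),\qquad t_n\leq2t(x)+2,\qquad t_{j-1}\leq2t_j .$$
Let $\alpha_j$ be a shortest closed geodesic on $y_j$. It is simple.

Choose each pair $(\eta_{2j},\eta_{2j+1})$, for $0\leq j\leq n$, as in Proposition \ref{squares} for the point $y_j$. Label the steps starting at $\eta_{2j}$ and $\eta_{2j+1}$ by $(\alpha_j,t_j)$. This gives at least $(c^gN^{2h})^{n+1}$ chains, which we call the chains of $\gamma$. For such a chain, let $F^*$ be the weight of the chain obtained by reversing it and applying $\gamma^{-1}$.

A chain of $\gamma$ determines $\gamma$ up to $C_0$ choices, because its last base point is within bounded distance of $\gamma x$. The same holds for the reversed and translated chain, whose last base point is within distance $1$ of $\gamma^{-1}x$. Both chains start with a multicurve of extremal length at most $C_0N^2$ at $x$. So \eqref{kraft} gives
\begin{equation}\label{total}
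\sum_{\gamma\in\mathcal F}\ \sum_{\text{chains of }\gamma}(F+F^*)\leq C_0N^h .
\end{equation}

\smallskip
\emph{The product of the two weights.} Put $X_{n+1}=\gamma x$. By equivariance, we may compute $F^*$ without translating. A step labelled $(\alpha_j,t_j)$ is then traversed backwards with location $X_{j+1}$. In $F$ it is traversed forwards with location $X_{j-1}$ or $X_j$. All three points lie within $2t_j+1$ of $y_j$. At each of them the systole is at least $e^{-25t_j}$, and the length of $\alpha_j$ is at most
$$e^{4t_j+2}\sys(y_j)\leq e^6\max\{g,1/\sys(y_j)\}^{1/5}\sys(y_j)\leq g .$$
In either direction, the multicurve at which the step arrives has extremal length at most $gN^2e^{4t_j+4}\leq N^2e^{25t_j}$ at the location of the step. Finally, by Section \ref{background},
$$i(\eta_{2j},\eta_{2j+1})\leq gN^2,\qquad i(\eta_{2j+1},\eta_{2j+2})\leq gN^2e^{t_j+2}.$$
So Theorem \ref{weights} applies to each of the $2n+1$ steps, with $s=0$ or $s=t_j+2$. It gives
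$$F+F^*\geq\sqrt{FF^*}\geq N^{-(2n+1)h}\,e^{-hd_T(x,\gamma x)/2}\prod_{j=0}^nt_j^{-Cg}.$$

Insert this and the number of chains into \eqref{total}. The powers of $N$ cancel, and the factors $c^g$ can be absorbed into $t_j^{-Cg}$. We obtain
$$\sum_{\gamma\in\mathcal F}e^{-hd_T(x,\gamma x)/2}\prod_{j=0}^{n}t_j^{-Cg}\leq C_0,$$
where $n$ and the $t_j$ depend on $\gamma$, and $C_0$ does not depend on $\mathcal F$. Each $t_j$ is at least $\tau=\frac1{20}\log g$, so
$$\sum_{j=0}^n\log t_j\leq\frac{\log\tau}{\tau}\sum_{j=0}^nt_j\leq\frac{\log\tau}{\tau}\,d_T(x,\gamma x)+C_0 .$$
Therefore the Poincar\'e series of $G$ converges at $h/2+Cg(\log\tau)/\tau$.
\end{proof}

\section{Subgroups with Half the Growth}

Let $f$ be a pseudo-Anosov element, $x$ a point on its axis, and $\mathcal Y$ the set of $\Mod(S)$-translates of the axis. For $Y\in\mathcal Y$ let $\pi_Y$ be the closest point projection, and put $d_Y(A,B)=\diam(\pi_YA\cup\pi_YB)$. The lines $Y$ are strongly contracting \cite{Min96}. We use the following standard consequences \cite{BBF,Ya}. There is a $\kappa>0$ such that:
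\begin{itemize}
\item projections to $Y$ of points, and of other lines of $\mathcal Y$, have diameter at most $\kappa$;
\item if $d_Y(z,z')>\kappa$, then $[z,z']$ passes within $\kappa$ of $\pi_Yz$ and of $\pi_Yz'$;
\item if $Y\neq Y'$, then $\min\{d_Y(z,Y'),d_{Y'}(z,Y)\}\leq\kappa$ for every $z$.
\end{itemize}
Also, a geodesic with endpoints at bounded distance from $Y$ stays at bounded distance from $Y$.

\begin{proof}[Proof of Theorem \ref{lower}]
Let $\mathcal Y_R$ be the finite set of lines with $R-1<d_T(x,Y)\leq R$. Every orbit point $\gamma x$ lies on the $\gamma$-translate of the axis, and a given line accounts for $O(R)$ elements $\gamma$ with $d_T(x,\gamma x)\leq R$. Hence $\limsup_{R\to\infty} R^{-1}\log|\mathcal Y_R|\geq h$.

Let $Y,Y'\in\mathcal Y_R$ be distinct, and let $z\in\pi_{Y'}x$. If $d_Y(x,z)>\kappa$, then $[x,z]$ passes within $\kappa$ of both projections. It does so at distances from $x$ between $R-1-\kappa$ and $R$. It follows that in all cases $d_Y(x,Y')\leq L$, where $L=1+6\kappa$.

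Choose a power of $f$ with translation length $T\geq100L$. For $Y\in\mathcal Y_R$ let $f_Y$ be a conjugate of this power with axis $Y$. Let $G_R$ be the group generated by the $f_Y$. Consider a nonempty reduced word $\gamma=f_{Y_1}^{k_1}\cdots f_{Y_n}^{k_n}$. Let $\gamma_i$ be the product of its first $i$ syllables, and put $Z_i=\gamma_{i-1}Y_i=\gamma_iY_i$. Consecutive lines $Z_i$ are distinct, and
$$d_{Z_i}(\gamma_{i-1}x,Z_{i-1})\leq L,\quad d_{Z_i}(\gamma_ix,Z_{i+1})\leq L,\quad d_{Z_i}(\gamma_{i-1}x,\gamma_ix)\geq100L .$$
If $d_{Z_i}(x,\gamma_{i-1}x)\leq2L$, then $d_{Z_i}(x,Z_{i+1})>\kappa$. So $d_{Z_{i+1}}(x,Z_i)\leq\kappa$, and $d_{Z_{i+1}}(x,\gamma_ix)\leq2L$. By induction $d_{Z_i}(x,\gamma_{i-1}x)\leq2L$ for all $i$. By symmetry $d_{Z_i}(\gamma x,\gamma_ix)\leq2L$.

Thus $\gamma\neq1$, so $G_R$ is free on the $f_Y$. Moreover $[x,\gamma x]$ passes within $4L$ of each of $\pi_{Z_i}(\gamma_{i-1}x)$ and $\pi_{Z_i}(\gamma_ix)$. The subsegments joining consecutive such points, and the two endpoints, cover $[x,\gamma x]$. Each has length bounded in terms of $R$, or stays near some $Z_i$. The lines $Z_i$ lie in a bounded neighborhood of $G_Rx$. So $G_Rx$ is quasiconvex.

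Each generator moves $x$ by at most $2R+T$, so $\delta(G_R)\geq\log|\mathcal Y_R|/(2R+T)$. For suitable large $R$ this exceeds $h/2-\epsilon$.
\end{proof}

\section{The Dimension of the Limit Set}

\begin{proof}[Proof of Theorem \ref{dim}]
Here constants may depend on $G$ and on a point $x$. Use Dehn--Thurston coordinates on $MF\cong\mathbb R^h$. Lebesgue measure is then the Thurston measure, which is $\Mod(S)$-invariant and homogeneous of degree $h$. By \cite{LS},
$$|i(\zeta,\eta)-i(\zeta',\eta)|\leq C_0\|\zeta-\zeta'\|\,\|\eta\| .$$
Since $\Ext_y(\zeta)^{1/2}=\sup_\eta i(\zeta,\eta)/\Ext_y(\eta)^{1/2}$, the function $\Ext_y^{1/2}$ is Lipschitz with constant $C_0e^{d_T(x,y)}$.

Let $\mathcal Z$ be the set of foliations $\zeta$ over the limit set with $\Ext_x(\zeta)\leq1$. The ray from $x$ to a limit point stays in a bounded neighborhood of $Gx$ \cite{KL}, and $\Ext(\zeta)$ decays like $e^{-2R}$ along the ray to $\zeta$. So for each $\zeta\in\mathcal Z$ and $R>0$ there is a $\gamma\in G$ with
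$$d_T(x,\gamma x)\leq R+C_0,\qquad\Ext_{\gamma x}(\zeta)\leq C_0e^{-2R}.$$
By the Lipschitz bound, the second inequality persists, with a larger constant, on the ball of radius $e^{-2R}$ about $\zeta$. Each set $\{\Ext_{\gamma x}\leq C_0e^{-2R}\}$ has measure $O(e^{-hR})$. Hence the $e^{-2R}$-neighborhood of $\mathcal Z$ has measure at most $e^{(\delta(G)-h+o(1))R}$ as $R\to\infty$. So $\mathcal Z$ has upper box dimension at most $h-(h-\delta(G))/2$. As $\mathcal Z$ is a cone over the limit set, the first bound follows. The second follows from Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} G. Arzhantseva and C. Cashen, \emph{Cogrowth for group actions with strongly contracting elements}, Ergodic Theory Dynam. Systems 40 (2020).

\bibitem{ABEM} J. Athreya, A. Bufetov, A. Eskin and M. Mirzakhani, \emph{Lattice point asymptotics and volume growth on Teichm\"uller space}, Duke Math. J. 161 (2012).

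\bibitem{BKN} M. Bertola, D. Korotkin and C. Norton, \emph{Symplectic geometry of the moduli space of projective structures in homological coordinates}, Invent. Math. 210 (2017).

\bibitem{BBF} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).

\bibitem{BM} J. Bourgain and V. Milman, \emph{New volume ratio properties for convex symmetric bodies in $\mathbb R^n$}, Invent. Math. 88 (1987).

\bibitem{Bow} L. Bowen, \emph{Free groups in lattices}, Geom. Topol. 13 (2009).

\bibitem{Bus} P. Buser, \emph{Geometry and Spectra of Compact Riemann Surfaces}, Birkh\"auser, 1992.

\bibitem{CS} K. Clarkson and P. Shor, \emph{Applications of random sampling in computational geometry, II}, Discrete Comput. Geom. 4 (1989).

\bibitem{CRSZ} M. Cordes, J. Russell, D. Spriano and A. Zalloum, \emph{Regularity of Morse geodesics and growth of stable subgroups}, J. Topol. 15 (2022).

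\bibitem{Cor} K. Corlette, \emph{Hausdorff dimensions of limit sets I}, Invent. Math. 102 (1990).

\bibitem{Cou} R. Coulon, \emph{Patterson--Sullivan theory for groups with a strongly contracting element}, Ergodic Theory Dynam. Systems 44 (2024).

\bibitem{CDS} R. Coulon, F. Dal'Bo and A. Sambusetti, \emph{Growth gap in hyperbolic groups and amenability}, Geom. Funct. Anal. 28 (2018).

\bibitem{DGO} F. Dahmani, V. Guirardel and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).

\bibitem{FM} B. Farb and L. Mosher, \emph{Convex cocompact subgroups of mapping class groups}, Geom. Topol. 6 (2002).

\bibitem{GM} F. Gardiner and H. Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991).

\bibitem{Gek} I. Gekhtman, \emph{Dynamics of convex cocompact subgroups of mapping class groups}, arXiv:1204.1741.

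\bibitem{GeMa} I. Gekhtman and B. Ma, \emph{Dynamics of subgroups of mapping class groups}, arXiv:2311.03779.

\bibitem{Hub} J. Hubbard, \emph{Teichm\"uller Theory and Applications to Geometry, Topology, and Dynamics}, Vol. 1, Matrix Editions, 2006.

\bibitem{KL} A. Kent and C. Leininger, \emph{Shadows of mapping class groups: capturing convex cocompactness}, Geom. Funct. Anal. 18 (2008).

\bibitem{Ker} S. Kerckhoff, \emph{The asymptotic geometry of Teichm\"uller space}, Topology 19 (1980).

\bibitem{Kes} H. Kesten, \emph{Symmetric random walks on groups}, Trans. Amer. Math. Soc. 92 (1959).

\bibitem{LS} F. Luo and R. Stong, \emph{Dehn--Thurston coordinates for curves on surfaces}, Comm. Anal. Geom. 12 (2004).

\bibitem{Mas} H. Masur, \emph{The Teichm\"uller flow is Hamiltonian}, Proc. Amer. Math. Soc. 123 (1995).

\bibitem{Min93} Y. Minsky, \emph{Teichm\"uller geodesics and ends of hyperbolic $3$-manifolds}, Topology 32 (1993).

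\bibitem{Min96} Y. Minsky, \emph{Quasi-projections in Teichm\"uller space}, J. Reine Angew. Math. 473 (1996).

\bibitem{Rag} K. Ragosta, \emph{Growth rates, stable subgroups, and regular languages}, arXiv:2607.01872.

\bibitem{Th} W. Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, arXiv:math/9801039.

\bibitem{Wol} S. Wolpert, \emph{The length spectra as moduli for compact Riemann surfaces}, Ann. of Math. 109 (1979).

\bibitem{Ya} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019).

\end{thebibliography}

\end{document}
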